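# The sharp variance threshold in the Boolean matrix small-ball inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akbas and Sra proved a small-ball inequality at radius $r$ for signed sums of matrices of small Frobenius norm, assuming that the variance is at most $\nu_0r^2$ for a small constant $\nu_0$. We prove it for every $\nu_0<1/4$ and show that it fails for $\nu_0>1/4$. More generally, many signings have largest eigenvalue at most that of the free semicircular model, up to a dimension-free error. It follows that every graph of maximum degree $\Delta$ has a signing of norm at most $(2+o(1))\sqrt\Delta$, and that the asymptotically optimal constant in Kadison–Singer signing is $2$.

## 1. Introduction

Let $A_1,\dots,A_n$ be real symmetric $d\times d$ matrices, let $A(x)=\sum_ix_iA_i$, and let $s$ be uniform on $\{\pm1\}^n$. Put
$$\sigma^2=\Big\|\sum_iA_i^2\Big\|,\quad \nu=\min_{U\in O(d)}\Big\|\sum_i(A_i-P_UA_i)^2\Big\|,\quad q=\max_i\operatorname{tr}A_i^2,\quad \tau=\sum_i\operatorname{tr}A_i^2,$$
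where $P_U$ takes the diagonal part in the basis $U$. Define
$$Z_\beta(r)=\mathbb E\Big[\det\big(I-r^{-2}A(s)^2\big)^\beta\,\mathbf 1_{\{\|A(s)\|<r\}}\Big].$$
Throughout, $C,c>0$ are absolute constants that may change from line to line.

### Previous results

Akbas and Sra [AS1, Theorem 1.1] proved that
$$Z_\beta(r)\ge\exp(-C_1\max(1,\beta)\tau/r^2)\qquad\text{if }\nu\le\nu_0r^2\text{ and }q\le q_1r^2,$$
for unspecified universal constants $\nu_0,q_1,C_1$. This gives a signing of norm at most $C\sqrt{\nu+q}$. Good leading constants are known in special cases. The best I know of are the following.

* **Graph signings.** Bilu and Linial [BL] conjectured the bound $2\sqrt{\Delta-1}$. It holds for the largest eigenvalue, and hence for bipartite graphs [MSS1], but is false in general [Xu, B1]. For general graphs the coefficient of $\sqrt{\Delta-1}$ was lowered from $2\sqrt2$ [RS] to $(3+\sqrt5)/2$ [LZ], then to $1+\sqrt2$ [B1], and most recently to $\sqrt5$ [B2].
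* **Kadison–Singer.** For rank-one $A_i\succeq0$ with $\sum A_i=I$ and $\operatorname{tr}A_i\le\delta$, there is a signing of norm at most $(2\sqrt2+o(1))\sqrt\delta$ as $\delta\to0$ [MSS2, BCMS]. No constant below $2$ is possible [AS1, Proposition C.1].
* **Intrinsic freeness.** Random signs give $(2+o(1))\sigma$ when certain covariance and size parameters are smaller than $\sigma$ by a power of $\log d$ [BBvH, BvH].

### New results

Let $\nu_*=\min(\nu,\sigma^2)$.

**Theorem 1.** Let $0<\varepsilon\le1/2$ and $r>0$. If $\nu_*\le(1-\varepsilon)r^2/4$ and $q\le\varepsilon^Cr^2$, then for all $\beta\ge0$,
$$Z_\beta(r)\ge\exp\Big(-\big(\varepsilon^{-C}+32\beta/\varepsilon\big)\frac{\tau}{r^2}\Big).$$
Conversely, for all $\nu_0>1/4$ and $q_1>0$ there are examples with $\nu\le\nu_0r^2$, $q\le q_1r^2$ and $Z_\beta(r)=0$.

The entropy statement of [AS1, Theorem 1.1] extends to the same range, since its left side equals $-\log Z_\beta(r)$ for the Gibbs law.

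Theorem 1 follows from a comparison with the quantity
$$\Lambda(A_0,A)=\inf_{Y\succ0}\lambda_{\max}\Big(A_0+Y+\sum_iA_iY^{-1}A_i\Big).$$
Clearly $\Lambda(0,A)\le2\sigma$. By Lehner's formula [L], which we do not need, $\Lambda$ is the top of the spectrum of $A_0\otimes1+\sum A_i\otimes\mathbf s_i$ for free semicircular $\mathbf s_i$.

**Theorem 2.** Let $0<\varepsilon\le1/2$, let $A_0$ be symmetric, and assume $\sigma\le1$. Let $D_1,\dots,D_n$ be diagonal matrices of any common size, and suppose $w_i:=\|A_i\|_F^2+\|D_i\|_F^2\le\varepsilon^C$ for all $i\ge 1$. Then, with probability at least $\exp(-\varepsilon^{-C}\sum_iw_i)$,
$$\lambda_{\max}(A_0+A(s))\le\Lambda(A_0,A)+\varepsilon\qquad\text{and}\qquad\|D(s)\|\le\varepsilon .$$

**Corollary 3.** There is $c\in(0,1/2)$ such that, in every dimension,
$$\min_s\|A(s)\|\le2\sqrt{\nu_*}+C\big(\nu_*^{1/2-c}q^c+\sqrt q\big).$$
In particular:

1. Every graph of maximum degree $\Delta$ has a signed adjacency matrix of norm at most $2\sqrt\Delta+C\Delta^{1/2-c}$.
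2. If $A_i\succeq0$ are real or complex, $\sum A_i=I$ and $\operatorname{tr}A_i\le\delta\le1$, then some signing has norm at most $2\sqrt\delta+C\delta^{1/2+c}$.
3. If $\|A_i\|\le1$ and $\|A_i\|_F^2\le\delta n$ with $\delta\le1$, then some signing has norm at most $(2+C\delta^c)\sqrt n$.

The constant $2$ is optimal in items 1 and 2. The exponent $c$ is small, so these bounds improve the earlier ones only for large $\Delta$ and small $\delta$. No efficient algorithm is claimed.

### Method and notation

The main new tool is Proposition 8. By iterating Ehrhard symmetrization, it finds one vector $g$ that satisfies sharp Gaussian convex constraints together with nonconvex lower bounds on $\sum g_i^2B_i$. We use such vectors as the steps of a walk in the cube, along which $\Lambda$ barely increases. The proofs use only classical facts; borrowed ideas are credited where they appear.

We identify a family $R=(R_i)$ of real matrices of a common, possibly rectangular, size with the map $R(x)=\sum x_iR_i$. Write
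$$\operatorname{row}(R)=\Big\|\sum R_iR_i^T\Big\|^{1/2},\quad\operatorname{col}(R)=\Big\|\sum R_i^TR_i\Big\|^{1/2},\quad\sigma(R)=\max(\operatorname{row}R,\operatorname{col}R),$$
$$\operatorname{fr}(R)=\max_i\|R_i\|_F\ \le\ v(R)=\max_{|x|=1}\|R(x)\|_F.$$
Let $\gamma_n$ be standard Gaussian measure, $\varphi_n$ its density, and $\Phi$ the normal distribution function.

## 2. A Gaussian estimate

The determinant tilt and the use of matrix-weighted Poincaré inequalities come from [AS2]; see also [BK, CE]. What we need in addition is the sharp constant on the row variance.

**Proposition 4.** Let $0<\alpha\le1/2$, $\operatorname{row}(R)^2\le1-\alpha$ and $\operatorname{col}(R)^2\le\alpha^3/200$. Let $f$ be the probability density with respect to $\gamma_n$ proportional to $\det(I-R(g)R(g)^T)^3\mathbf 1_{\{\|R(g)\|<1\}}$. Then for all $u\in\mathbb R^n$,
$$\int|\partial_uf|\,d\gamma_n\le\frac{10}\alpha\|R(u)\|_F,\qquad\int\langle u,g\rangle^2f\,d\gamma_n\le|u|^2 .$$

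*Proof.* Let $X_i=\begin{pmatrix}0&R_i\\R_i^T&0\end{pmatrix}$ be the symmetric dilation of $R_i$. Put $X=X(g)$ and $G=(I-X)^{-1}$. On $\{\|X\|<1\}$ we have $G\succeq I/2$ and $f\,d\gamma_n\propto e^{-\Psi}dg$, where
$$\Psi=\tfrac12|g|^2+U,\qquad U=-3\log\det(I-X),\qquad\partial_{ij}U=3\operatorname{tr}(GX_iGX_j).$$
In this proof $\mathbb E$ refers to this even measure.

*Step 1: a Poincaré inequality.* Let $W\in\{1,G,G\otimes G\}$ and $|y|_W^2=y^TWy$. We claim that every affine vector-valued function $F$ satisfies
$$\min_z\mathbb E|F-z|_W^2\le\sum_i\mathbb E|\partial_iF|_W^2,\tag{1}$$
where $z$ ranges over constant vectors.

Work first on the smooth bounded convex domain $\{\Psi<k\}$, with inner product $\langle u,u'\rangle=\int u^Twu'$ and $w=We^{-\Psi}$. Put $\Gamma_i=w^{-1}\partial_iw$ and $\mathcal Lu=\sum_i(\partial_i+\Gamma_i)\partial_iu$. For smooth $u=(u^a)$ with zero normal derivative, two integrations by parts give
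$$\|\mathcal Lu\|^2=\sum_{i,j}\|\partial_{ij}u\|^2+\int_{\partial}\sum_{a,b}w_{ab}\,\mathrm{II}(\nabla u^a,\nabla u^b)-\sum_{i,j}\langle\partial_ju,(\partial_j\Gamma_i)\partial_iu\rangle .$$
Here $\mathrm{II}\succeq0$ is the second fundamental form of the boundary, so the first two terms are nonnegative.

For $W=G$ we have $\partial_j\Gamma_i=X_iGX_jG-(\partial_{ij}\Psi)I$. Set $Y_i=G^{1/2}X_iG^{1/2}$, $p_i=G^{1/2}\partial_iu$ and $T_{abc}=\sum_i(Y_i)_{ab}(p_i)_c$. Then
$$\sum_{i,j}p_j^TY_iY_jp_i=\sum_{a,b,c}T_{abc}T_{acb}\le\sum_{a,b,c}T_{abc}^2=\sum_{i,j}\operatorname{tr}(Y_iY_j)\,p_i^Tp_j .$$
The right side is one third of the contribution of $\nabla^2U$. For $W=G\otimes G$ there are two such terms, one for each factor, and each is bounded in the same way after fixing the index of the other factor. For $W=1$ there is none.

In every case, therefore, $\|\mathcal Lu\|^2\ge\sum_i\|\partial_iu\|^2$. The Neumann eigenfunctions of $-\mathcal L$ are smooth up to the boundary, so every nonzero eigenvalue is at least $1$. The kernel consists of the constants. This proves (1) on $\{\Psi<k\}$. Now let $k\to\infty$, using that $We^{-U}$ is bounded.

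*Step 2: a continuity argument.* Let $H\in\{1,G\}$, and put
$$\hat H=(\mathbb EH)^{-1/2}H(\mathbb EH)^{-1/2},\qquad M=\mathbb E[G\otimes\hat H],\qquad K=\mathbb E[X\otimes\hat H].$$
Apply (1) with $W=G\otimes H$ and $F=((I-X)\otimes(\mathbb EH)^{-1/2})y$. The minimum equals $y^T(I-K-M^{-1})y$, so
$$I-K\preceq M^{-1}+\sum_i(X_i\otimes I)M(X_i\otimes I).\tag{2}$$
Let $\Theta=\operatorname{diag}(\frac4\alpha I,(1+\frac\alpha2)I)$, with the blocks of the dilation. The hypotheses give
$$\Theta^{-1}+\sum_iX_i\Theta X_i\preceq(1-\alpha/4)I.$$

Suppose that $\|K\|<\alpha/4$ for all the families $\lambda R$, $0\le\lambda\le1$. We claim that then $M\prec\Theta\otimes I$. Indeed, $M$ is continuous in $\lambda$ and equals $I$ at $\lambda=0$. At the first $\lambda$ where the claim fails, $M\preceq\Theta\otimes I$ and $M^{-1}-\Theta^{-1}\otimes I$ has a unit null vector. Testing (2) on this vector gives $1-\|K\|\le1-\alpha/4$, a contradiction.

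*Step 3: bounding $K$.* For $H=1$ we have $K=\mathbb EX=0$. Hence $\mathbb EG\preceq(4/\alpha)I$.

For $H=G$, the matrix $K$ is the dilation of $\sum_iR_i\otimes J_i$, where $J_i=\mathbb E[g_i\hat G]$. Apply (1) with $W=G$ and $F=\sum_ig_i(\mathbb EG)^{-1/2}y_i$. The minimizer is $z=(\mathbb EG)^{-1/2}\sum_iJ_iy_i$. Since $\mathbb EF=0$,
$$|z|^2\le\mathbb E|F-z|^2\le2\,\mathbb E|F-z|_G^2\le2\sum_i|y_i|^2 .$$
Thus $\operatorname{row}(J)^2\le8/\alpha$, and $\|K\|\le\operatorname{row}(J)\operatorname{col}(R)\le\alpha/5$. The same holds for each $\lambda R$. Step 2 now gives $\mathbb E[G\otimes G]\preceq16\alpha^{-2}I$.

*Step 4.* Let $a=\langle u,g\rangle$ and $b=\partial_uU$. By (1), $\mathbb Ea^2\le|u|^2$. Extended by zero, $e^{-\Psi}$ is $C^2$ with Gaussian decay. Integration by parts gives $\mathbb E(a+b)^2=|u|^2+\mathbb E\partial_u^2U$ and $\mathbb E[a(a+b)]=|u|^2$. Therefore
$$\mathbb Eb^2\le\mathbb E\partial_u^2U\le96\alpha^{-2}\|R(u)\|_F^2 .$$
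Finally, $\int|\partial_uf|\,d\gamma_n=\mathbb E|b|$. ∎

## 3. Selecting a step

### Seminorm constraints

For a seminorm $N$ on $\mathbb R^n$, let $\mu(N)$ be the infimum of the numbers $m$ for which there exist:

* a linear map $L:\mathbb R^n\to\mathbb R^p$ and a seminorm $\|\cdot\|_*$ on $\mathbb R^p$ with $N(x)\le\|Lx\|_*$;
* an even $C^1$ probability density $\rho$ on $\mathbb R^p$, with finite first moment and vanishing outside $\{\|z\|_*<1\}$, such that $\int|\partial_{Le_i}\rho|\le m$ for all $i$.

The functional $\mu$ is positively homogeneous. It does not increase when the coordinates are multiplied by numbers in $[-1,1]$. Product densities show that $\mu(\max(N_1,N_2))\le\mu(N_1)+\mu(N_2)$.

**Lemma 5.** For a family $R$ and a linear map $L$ on $\mathbb R^n$,
$$\mu(\|R(L\,\cdot)\|)\le\max_i\big(40\,\sigma(R)|Le_i|+20\|R(Le_i)\|_F\big).$$
In particular, $\mu(\|R(\cdot)\|)\le40\sigma(R)+20\operatorname{fr}(R)$. For a diagonal family, $\mu(\|D(\cdot)\|)\le\pi\operatorname{fr}(D)$; thus $\mu(\|\cdot\|_\infty)\le\pi$.

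*Proof.* We may assume $R\ne0$. Apply Proposition 4 to $R'=R/(40\sigma(R))$ with $\alpha=1/2$. It gives $\int|\partial_u(f\varphi_n)|\le|u|+20\|R'(u)\|_F$. Take $\|z\|_*=\|R(z)\|$, and let $\rho$ be the density of $g/(40\sigma(R))$, where $g$ has density $f\varphi_n$.

For a diagonal family, let $Lx$ be the diagonal of $D(x)$ and take $\rho(z)=\prod_j\cos^2(\pi z_j/2)$ on $(-1,1)^p$. Its Fisher information matrix is $\pi^2I$, so $\int|\partial_u\rho|\le\pi|u|$. ∎

### Two operations

Symmetrization was used for vector balancing by Banaszczyk [Ba]. Tracking directional variation comes from Guo, Fang and Lu [GFL], and keeping auxiliary coordinates at their means follows Karingula and Lovett [KL].

A *pair* $(K,f)$ consists of an open convex set $K\subset\mathbb R^n\times\mathbb R^p$, $p\ge0$, and a probability density $f(y,z)$ with respect to $d\gamma_n(y)\,dz$. We require that $f=0$ almost everywhere off $K$, that $z$ be integrable, and that
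$$V(f):=\max_iV_i(f)<\infty,\qquad V_i(f)=\int\varphi_n(y)\,d|D_{y_i}f|.$$
Here $D_{y_i}f$ is the distributional derivative.

For a compactly supported smooth function $\zeta(y_i)$ with $|\zeta|\le1$, integration by parts gives $\mathbb E_f[y_i\zeta-\zeta']\le V(f)$. Approximating $\tanh$ shows that $y$ is integrable. Approximating $\pm1$ then shows that the barycenter $(\bar y,\bar z)$, which lies in $K$, satisfies
$$\|\bar y\|_\infty\le V(f).\tag{3}$$

**Adding a constraint.** Let $L,\|\cdot\|_*,\rho,m$ be as in the definition of $\mu(N)$, and let $\kappa>0$. Put
$$K'=\{(y,z,z'):(y,z)\in K,\ \|z'-Ly/\kappa\|_*<1\},\qquad f'=f(y,z)\,\rho(z'-Ly/\kappa).$$
Then $V(f')\le V(f)+m/\kappa$. The law of $(y,z)$ is unchanged, and $\bar z'=L\bar y/\kappa$. Consequently
$$(y,z,\bar z')\in K'\ \Longrightarrow\ (y,z)\in K\ \text{ and }\ N(y-\bar y)<\kappa.\tag{4}$$

**Lemma 6 (symmetrization).** For every pair $(K,f)$ there is a pair $(K^*,f^*)$ with the same $z$-marginal, with $V(f^*)\le V(f)$, and with the following property. Let $(y,z)\in K^*$, and suppose that each $E_i\subset\mathbb R$ meets every open interval of Gaussian measure greater than $\Phi(y_i)$. Then $(g,z)\in K$ for some $g\in\prod_iE_i$.

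*Proof.* Fix $i$. On each line parallel to $e_i$, replace the section $I$ of $K$ by $(-\infty,\Phi^{-1}(\gamma_1(I)))$. Replace $f$ on that line by its nonincreasing rearrangement with respect to $\gamma_1$. The new set is open by Fatou's lemma. It is convex by Ehrhard's inequality [E], which says that $I\mapsto\Phi^{-1}(\gamma_1(I))$ is concave under Minkowski combinations of intervals. The new density vanishes almost everywhere off the new set, and has the same $z$-marginal.

The variation $V_i$ does not increase. This follows from the coarea formula on each line, because half-lines minimize Gaussian perimeter. For $j\ne i$, use the difference-quotient formula
$$V_j(f)=\sup_{h>0}\frac1h\int|f(y+he_j,z)-f(y,z)|\min_{0\le a\le h}\varphi_n(y+ae_j)\,dy\,dz .$$
Rearrangement is a contraction in $L^1(\gamma_1)$, so $V_j$ does not increase either.

Perform this operation for $i=1,\dots,n$. Given $(y,z)\in K^*$, undo the operations in reverse order. At stage $i$ the relevant section has measure greater than $\Phi(y_i)$, so $y_i$ can be replaced by a point of $E_i$. ∎

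A first consequence is a form of the signing theorem of [GFL]:
$$\min_{s\in\{\pm1\}^n}N(s)\le20\,\mu(N).\tag{5}$$
To see this, start from $(\mathbb R^n,1)$, add the constraint $N$ with $m>\mu(N)$ and $\kappa=10m$, and symmetrize. By (3), the resulting barycenter has $\Phi(\bar y_i)\ge\Phi(-0.1)>0.46$. Every interval of Gaussian measure above $0.46$ contains $1/2$ or $-1/2$. Lemma 6 and (4) give $g\in\{\pm1/2\}^n$ with $N(g)<10m$, and (5) follows.

**Lemma 7 (final rounding).** Let $A$ be a symmetric family with $\sigma(A)\le1$ and $\operatorname{fr}(A)\le\delta\le1$, and let $\mu(N)\le\delta$. If $x\in[-1,1]^n$ and $\sum(1-x_i^2)A_i^2\preceq aI$, then some signing $s$ satisfies
$$\|A(s-x)\|\le C\sqrt{a+\delta},\qquad N(s-x)\le C\delta.$$

*Proof.* We use dyadic rounding [LSV]. By changing signs, assume $x\ge0$. Then $p_i=(1-x_i)/2$ satisfies $\sum p_iA_i^2\preceq aI$. By approximation from below, assume $p\in2^{-J}\mathbb Z^n$.

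For $j=J,\dots,1$, let $F_j$ be the set of $i$ for which the current $p_i$ is an odd multiple of $2^{-j}$. Apply (5) and Lemma 5 to a maximum of three normalized seminorms. This gives $\xi\in\{\pm1\}^{F_j}$ with
$$N(\xi)\le C\delta,\qquad\Big\|\sum\xi_iA_i^2\Big\|\le C\delta,\qquad\|A(\xi)\|\le C\Big\|\sum_{i\in F_j}A_i^2\Big\|^{1/2}+C\delta .$$
Replace $p$ by $p+2^{-j}\xi$.

Throughout, $p\in[0,1]^n$ and $\sum p_iA_i^2\preceq(a+C\delta)I$. Since $p_i\ge2^{-j}$ on $F_j$ before the update, we get $\|A(\xi)\|\le C2^{j/2}\sqrt{a+\delta}$. At the end $p\in\{0,1\}^n$. Put $s_i=1-2p_i$ and sum the errors. ∎

### The selection principle

**Proposition 8.** Let $0<\alpha\le1/2$. Suppose we are given at most ten families $R$, ten seminorms $N$, and ten families $B$ of positive semidefinite matrices, all on $\mathbb R^n$. Then there is one $g\in\mathbb R^n$ with $\|g\|_\infty\le C\alpha^{-2}$ such that, for all of them,

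**(a)** $R(g)R(g)^T\preceq(1+2\alpha)\sum_iR_iR_i^T+C\alpha^{-6}\big(\operatorname{col}(R)^2+\operatorname{fr}(R)^2\big)I$;

**(b)** $N(g)\le C\alpha^{-2}\mu(N)$;

**(c)** $\sum_ig_i^2B_i\succeq(1-\alpha)\sum_iB_i-C\alpha^{-5}\big(\sigma(B)+\operatorname{fr}(B)\big)I$.

*Proof.* We begin with a scalar construction. For $u\in L^2(\gamma_1)$ let
$$u^\uparrow(y)=\inf\{a:\gamma_1(u\le a)\ge\Phi(y)\}.$$
This function is nondecreasing and has the same law as $u$. Moreover, $\{u\ge u^\uparrow(y)\}$ meets every set of measure greater than $\Phi(y)$. Define
$$u_0(y)=y^2-1,\qquad\chi_j=u_{j-1}^\uparrow,\qquad a_j=\int y\chi_j\,d\gamma_1\ge0,\qquad u_j(y)=\chi_j(y)-a_jy .$$
All these functions have mean zero, and $\|u_j\|_2^2=\|u_{j-1}\|_2^2-a_j^2$. Thus $\sum a_j^2\le2$.

Let $J$ be the first index with $a_J\le\alpha/8$. Then $J\le1+128\alpha^{-2}$ and $\sum_{j<J}a_j\le16/\alpha$. Since $1-\Phi\le4\varphi_1$ on $[-1,\infty)$,
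$$-\chi_J(-1)\le\int_{[-1,\infty)}(1-\Phi)\,d\chi_J\le4\int\varphi_1\,d\chi_J=4a_J\le\alpha/2.\tag{6}$$

Next we build a sequence of pairs. Discard zero families. For each $R$, let $W_R$ be the right side of (a). If the constant in (a) is large, the direct sum of the families $W_R^{-1/2}R$ satisfies the hypotheses of Proposition 4. This gives a pair with $\bar y=0$ and $V\le\alpha^2/100$, whose convex set enforces (a).

Add the constraints $N$ and $\|\cdot\|_\infty$, each with $\kappa=C\alpha^{-2}m$. Here $m$ is slightly larger than the corresponding value of $\mu$; compactness removes this excess at the end.

Now, for $j=1,\dots,J$, symmetrize the current pair and call its $y$-barycenter $\bar y^j$. If $j<J$, then add each constraint $\|B(\cdot)\|$ with
$$\kappa_B=C\alpha^{-4}(\sigma(B)+\operatorname{fr}(B)).$$
By Lemma 5 and the bound on $J$, large constants ensure $V\le\alpha^2/32$ throughout. Hence $\|\bar y^j\|_\infty\le\alpha^2/32$ for all $j$.

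Start from the barycenter of the last pair, with $y^J=\bar y^J$, and undo all the operations. The auxiliary coordinates stay at their means, which later operations did not change. Lemma 6 and (4) give $y^{J-1},\dots,y^0=g$ such that $g$ satisfies (a), (b) and the $\ell_\infty$ bound, and
$$u_{j-1}(y_i^{j-1})\ge\chi_j(y_i^j)\quad(1\le j\le J),\qquad\|B(y^j-\bar y^j)\|\le\kappa_B\quad(1\le j<J).$$
Telescoping the first inequalities and using (6),
$$g_i^2-1\ge\sum_{j<J}a_jy_i^j-\alpha/2 .$$
Multiply by $B_i$ and sum over $i$. Since $B(y^j)\succeq-\frac{\alpha^2}{32}\sum_iB_i-\kappa_BI$ and $\sum_{j<J}a_j\le16/\alpha$, we obtain (c). ∎

## 4. Two matrix lemmas

The first is a crossing estimate of the kind used in [BBvH]. For families $P,Q$, let $P\diamond Q$ be the family of block rows $(P\diamond Q)_j=[P_1Q_j,\dots,P_nQ_j]$.

**Lemma 9.** We have
$$\operatorname{col}(P\diamond Q)\le v(P)v(Q),\quad\operatorname{row}(P\diamond Q)\le\operatorname{row}(P)\operatorname{row}(Q),\quad\operatorname{fr}(P\diamond Q)\le\operatorname{col}(P)\operatorname{fr}(Q).$$

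*Proof.* The last two bounds follow by expanding the definitions. The first asks us to bound $\sum_{i,j}w_j^TP_iQ_ju_i$ when $\sum|u_i|^2=\sum|w_j|^2=1$. This sum equals
$$\sum_{a,b,c}\Big(\sum_i(P_i)_{ab}(u_i)_c\Big)\Big(\sum_j(Q_j)_{bc}(w_j)_a\Big),$$
which is at most $v(P)v(Q)$ by Cauchy–Schwarz. ∎

The second uses a row–column splitting of the type found in the operator-space Grothendieck theorem [PS].

**Lemma 10.** Let $S(Z)=\sum\psi_iA_iZA_i$, with $A_i$ symmetric and $\psi_i\ge0$. Suppose that $Y+\lambda S(Y^{-1})\prec H$ for some $Y\succ0$, where $\lambda\ge1$. For each $\zeta>0$ there are $Y_*\succeq\zeta I$ and a family $U$ such that, with $Z_*=Y_*^{-1}$,
$$Y_*+\lambda S(Z_*)\prec H+\zeta I,\qquad Z_*^{1/2}A_iZ_*^{1/2}=U_i+U_i^T,$$
$$\sum_i\psi_iU_i^TU_i\preceq I,\qquad v(U)\le v(A)/\zeta .$$

*Proof.* Among the admissible $Y$, maximize $\det Y\cdot\det(H-Y-\lambda S(Y^{-1}))$. The domain is bounded and open, and the function tends to zero at its boundary, so a maximizer exists. Put $Z=Y^{-1}$ and $M=(H-Y-\lambda S(Z))^{-1}$. Stationarity reads $M=Z+\lambda ZS(M)Z$.

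It follows that the positive map $T(X)=Z^{1/2}S(Z^{1/2}XZ^{1/2})Z^{1/2}$ satisfies $T(X)\preceq X$ for $X=Y^{1/2}MY^{1/2}\succ0$. So $T$ is power bounded on symmetric matrices. As $T$ is self-adjoint for the Frobenius inner product, it is a Frobenius contraction.

Put $Y_*=Y+\zeta I$. The corresponding map is $T_*(X)=KT(KXK)K$, where $K=Z_*^{1/2}Y^{1/2}$ is a symmetric contraction. Hence $P=\sum_{j\ge0}2^{-j}T_*^j(I)\succ0$ converges, and $T_*(P)\preceq2P$.

Work in an eigenbasis of $P$, with eigenvalues $p_a$. Let $\tilde A_i=Z_*^{1/2}A_iZ_*^{1/2}$, and define
$$(U_i)_{ab}=\frac{p_a}{p_a+p_b}(\tilde A_i)_{ab}.$$
The splitting and the bound on $v(U)$ are immediate.

Let $M_i=P^{1/2}\tilde A_iP^{-1/2}$, so that $\sum\psi_iM_i^TM_i=P^{-1/2}T_*(P)P^{-1/2}\preceq2I$. If $\xi$ has density $1/\cosh(\pi\xi)$, then $\mathbb Ee^{\mathrm i\xi u}=1/\cosh(u/2)$. Therefore $U_i=\frac12\mathbb E[P^{\mathrm i\xi}M_iP^{-\mathrm i\xi}]$. Convexity of $X\mapsto X^*X$ now gives $\sum\psi_iU_i^TU_i\preceq I/2$. ∎

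## 5. The walk

**Proposition 11.** There is an absolute constant $C'$ with the following property. Let $1/\eta$ be a sufficiently large integer and $\delta=\eta^{C'}$. Let $A_0$ be symmetric, let $A$ be a symmetric family with $\sigma(A)\le1$ and $v(A)\le\delta$, and let $\mu(N)\le\delta$. Then some $x\in[-1,1]^n$ satisfies
$$\lambda_{\max}(A_0+A(x))\le\Lambda(A_0,A)+8\sqrt\eta,\qquad\sum_i(1-x_i^2)A_i^2\preceq3\eta I,\qquad N(x)\le\eta .$$

We track a Lehner-type certificate that includes the unused variance. Potentials of this kind appear in [EJ, K]. The walk consists of epochs of $k$ steps, each step having variance $t$. The parameters are
$$\alpha=\eta^3,\qquad k=\eta^{-20},\qquad t=\eta^{100},\qquad\theta=kt=\eta^{80},\qquad\omega=\eta^{300}.$$

A scalar or matrix is *negligible*, written $O_\eta(\delta)$, if its norm is at most $\eta^{-C}\delta$. Only finitely many such exponents $C$ occur below, and they depend neither on $\delta\le1$ nor on the step. We choose $C'$ so that every negligible quantity has norm at most $\omega$.

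Call coordinate $i$ *alive* at $x$ if $1-x_i^2>\eta$. Set $\psi_i(x)=1-x_i^2$ for alive $i$ and $\psi_i(x)=0$ otherwise, and let
$$S_x(Z)=\sum_i\psi_i(x)A_iZA_i .$$
Only alive coordinates will move. The labels (a), (b), (c) refer to Proposition 8, and (b) is used together with Lemma 5.

**Lemma 12 (one step).** Let $x\in[-1,1]^n$, $B\succeq\eta I$, $Y\succeq\eta\theta B$ and $S_x(Y^{-1})\preceq B$. There is $g$ such that, with
$$h_i=\sqrt{t\psi_i(x)}\,g_i,\qquad x'=x+h,\qquad Y'=Y+(1+\eta)tB-A(h),$$
we have $\|h\|_\infty\le\eta^{43}$, $x'\in[-1,1]^n$, $N(h)\le\omega$, $Y'\succ0$, and
$$S_{x'}(Y'^{-1})\preceq\big(1-(1-\eta)t\big)S_x(Y^{-1})+\omega I,\tag{7}$$
$$S_{x'}(I)\preceq(1-t/2)S_x(I)+\omega I.\tag{8}$$
We may also require $g$ to satisfy (a) for one further family and (b) for two further seminorms.

*Proof.* Restrict to the alive coordinates and write $S=S_x$. We apply Proposition 8 once, to all the constraints listed below. The bounds on $h$ and $N(h)$ follow at once. They imply $x'\in[-1,1]^n$, because alive coordinates have $1-|x_i|>\eta/2$. Put
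$$E_i=\sqrt{\psi_i}A_i,\quad b_i=\frac{x_i}{\sqrt{\psi_i}},\quad Z=(Y+(1+\eta)tB)^{-1},\quad\Xi(g)=\sqrt t\,Z^{1/2}E(g)Z^{1/2}.$$
Then $\|Z\|\le\eta^{-82}$ and $|b_i|\le\eta^{-1/2}$. The family $\Xi$ has negligible $\operatorname{fr}$, and
$$\sigma(\Xi)^2\le t\|Z^{1/2}BZ^{1/2}\|\le t/(\eta\theta)=\eta^{19}.$$
By (b), $\|\Xi(g)\|\le\alpha$. Thus $Y'\succ0$ and $Y'^{-1}=Z^{1/2}(I-\Xi(g))^{-1}Z^{1/2}$.

With $u_i=\sqrt t\,b_ig_i$ and $\Xi=\Xi(g)$, we have the identities
$$1-x_i'^2=\psi_i(1-u_i)^2-tg_i^2,$$
$$(1-u_i)^2(I-\Xi)^{-1}=I+\Xi-2u_iI+(\Xi-u_iI)^2(I-\Xi)^{-1}.$$
Since $(1-\alpha)I\preceq(I-\Xi)^{-1}\preceq(1+2\alpha)I$, they yield
$$S_{x'}(Y'^{-1})\preceq S(Z)+\sqrt t\,L(g)+(1+2\alpha)t\,R(g)R(g)^T-(1-\alpha)t\sum_ig_i^2A_iZA_i.\tag{9}$$
Here
$$L(g)=\sum_iE_i\big(ZE(g)-2b_ig_iI\big)ZE_i,\qquad R(g)=\Big[E_i\big(ZE(g)-b_ig_iI\big)Z^{1/2}\Big]_i ,$$
and $R(g)$ is a block row.

Write $R=R'-R''$. The first part is $R'=(EZ)\diamond(EZ^{1/2})$. The block row $R_j''$ has the single nonzero block $b_jE_jZ^{1/2}$, in position $j$. Both families have negligible $\operatorname{col}$ and $\operatorname{fr}$: for $R'$ by Lemma 9, and for $R''$ directly.

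The matrix $L_j$ is $R_j'-2R_j''$ times the block column $(Z^{1/2}E_i)_i$, whose norm is at most $\|Z\|^{1/2}$. Since $L_j$ is symmetric, both $\sigma(L)$ and $\operatorname{fr}(L)$ are negligible. By (b), $L(g)$ is negligible. Also
$$\sum_jR_jR_j^T=S(ZS(Z)Z)+\sum_jx_j^2A_jZA_j-2\sum_jb_jE_jZE_jZE_j .$$
The last sum is negligible, because each $b_jZE_jZ$ is negligible and $\sum E_j^2\preceq I$.

Apply (a) to $R$. Apply (c) to the family $(A_iZA_i)$, whose $\sigma$ and $\operatorname{fr}$ are negligible. Then the right side of (9) is at most
$$S(Z)+(1+5\alpha)t\,S(ZBZ)+t\sum_i\big[(1+5\alpha)x_i^2-(1-2\alpha)\big]A_iZA_i+O_\eta(\delta).$$
The bracket is at most $-\psi_i+7\alpha\le-(1-\eta)\psi_i$. So this expression is at most
$$\big(1-(1-\eta)t\big)\,S\big(Z+(1+\eta)tZBZ\big)+\omega I.$$
Since $Z+(1+\eta)tZBZ\preceq Y^{-1}$, we obtain (7).

Finally,
$$S_{x'}(I)\preceq S(I)-2\sum_ix_ih_iA_i^2-t\sum_ig_i^2E_i^2 .$$
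The middle sum is negligible by (b). Applying (c) to $(E_i^2)$ gives (8). ∎

To iterate Lemma 12 we must keep $Y$ bounded below. This is the purpose of the epochs. Say that $(x,r)$ is *certified* if some $Y\succ0$ satisfies
$$A_0+A(x)+Y+(1+5\eta)S_x(Y^{-1})\prec rI .$$

**Lemma 13 (one epoch).** If $(x,r)$ is certified, then $k$ steps of Lemma 12 can be chosen to reach a point $x'$ such that $(x',r+4\eta\theta)$ is certified.

*Proof.* Apply Lemma 10 with $\psi=\psi(x)$, $\lambda=1+5\eta$, $H=rI-A_0-A(x)$ and $\zeta=\eta\theta$. Define
$$B=S_x(Z_*)+\eta I,\qquad\tilde B=Z_*^{1/2}BZ_*^{1/2},\qquad W=\tilde B+\frac\alpha\theta I,$$
$$Q_i=W^{-1/2}U_i,\qquad P_i=\sqrt{\psi_i}\,Q_i,\qquad F=P\diamond Q^T .$$
Since $U_i=Z_*^{1/2}A_iZ_*^{1/2}-U_i^T$,
$$\sum_i\psi_iU_iU_i^T\preceq(1+\alpha)\tilde B+(1+\alpha^{-1})I\preceq(1+\alpha)W .$$
Thus
$$\operatorname{row}(P)^2\le1+\alpha,\qquad\operatorname{col}(P)^2\le\theta/\alpha,\qquad v(P)=O_\eta(\delta).\tag{10}$$

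Let $x^l=x+y^l$ be the position after $l$ steps, and put
$$Y^l=Y_*+\big((1+\eta)lt+\eta\theta\big)B-A(y^l).$$
We maintain $Y^l\succ0$ and, for $0\le l\le k$,
$$\|Q(y^l)\|^2\le(1+\eta/2)\,lt,\qquad\|F(y^l)\|\le l\,\eta^{-8}\sqrt{t\theta},\tag{11}$$
$$S_{x^l}\big((Y^l)^{-1}\big)\preceq\big(1-(1-\eta)t\big)^lS_x(Z_*)+l\omega I.\tag{12}$$
These hold for $l=0$. Assume that they hold for some $l<k$.

*The next step is allowed.* Write $U=U(y^l)$. By (11), $UU^T\preceq(1+\eta/2)lt\tilde B+2\alpha I$. Therefore
$$U+U^T\preceq(1-3\alpha)I+(1-3\alpha)^{-1}UU^T\preceq I+(1+\eta)lt\tilde B .$$
Conjugating by $Y_*^{1/2}$ gives $Y^l\succeq\eta\theta B$. By (12), $S_{x^l}((Y^l)^{-1})\preceq B$. So Lemma 12 applies, and (7) gives (12) for $l+1$.

*The step can preserve (11).* Since $\|y^l\|_\infty\le\eta^{23}$, we have $\psi_i(x^l)=c_i^2\psi_i$ with $c_i^2\le1+\alpha$. We use the three extra constraints in Lemma 12.

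* The map $g\mapsto Q(h)$ has coefficients $\sqrt t\,c_iP_i$. By (a) and (10),
$$\|Q(h)\|^2\le t\big[(1+2\alpha)(1+\alpha)^2+C\alpha^{-7}\theta\big]+\omega\le(1+\eta/4)t .$$
* The map $g\mapsto F(h)$ has coefficients $\sqrt t\,c_j(P\diamond P^T)_j$. By Lemma 9 and (10), its $\operatorname{row}$ is at most $C\sqrt{t\theta/\alpha}$, and its $\operatorname{col}$ and $\operatorname{fr}$ are negligible. By (b), $\|F(h)\|\le\eta^{-8}\sqrt{t\theta}$.
* The map $g\mapsto Q(h)Q(y^l)^T$ has coefficients $\sqrt t\,c_iP_iQ(y^l)^T$. Its $\operatorname{row}$ is at most $2\sqrt t\,\|F(y^l)\|\le2\eta^{12}t$. Its $\operatorname{col}$ is at most $C\theta\sqrt{t/\alpha}\le\eta^{12}t$, and its $\operatorname{fr}$ is negligible. By (b), $\|Q(h)Q(y^l)^T\|\le\eta t/8$.

The second bound gives the estimate for $F(y^{l+1})$. The first and third give the estimate for $Q(y^{l+1})$, on expanding $Q(y^l+h)Q(y^l+h)^T$. This completes the induction.

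At $l=k$ we have $(1-(1-\eta)t)^k\le1-(1-2\eta)\theta$. Also $(1+5\eta)(1-2\eta)\ge1+2\eta$. Using (12) and $A(x^k)+Y^k=A(x)+Y_*+(1+2\eta)\theta B$, we obtain
$$\begin{aligned}&A_0+A(x^k)+Y^k+(1+5\eta)S_{x^k}\big((Y^k)^{-1}\big)\\&\qquad\preceq A_0+A(x)+Y_*+(1+5\eta)S_x(Z_*)+(2\eta\theta+2k\omega)I\prec(r+4\eta\theta)I.\end{aligned}$$
This proves the lemma. ∎

*Proof of Proposition 11.* Take a matrix $Y$ whose value in the definition of $\Lambda$ is less than $\Lambda+\sqrt\eta$. Then $Y+\sqrt\eta I$ certifies $(0,\Lambda+7\sqrt\eta)$.

Run $\lceil2\theta^{-1}\log(1/\eta)\rceil$ epochs. The level $r$ rises by at most $9\eta\log(1/\eta)\le\sqrt\eta$, which gives the eigenvalue bound. There are at most $\eta^{-101}$ steps in total. Hence $N(x)\le\eta$, and (8) gives $S_x(I)\preceq2\eta I$. The coordinates that are not alive contribute at most $\eta I$ to $\sum(1-x_i^2)A_i^2$. ∎

## 6. Proofs of the main results

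### Proof of Theorem 2

*Existence.* Let $\eta$ be the reciprocal of an integer, comparable to $c\varepsilon^2$ for a small $c$. Let $\delta$ be as in Proposition 11, and put $b=(\delta/100)^4\ge\varepsilon^C$. We show that a good signing exists whenever all $w_i\le b$.

As in [BJM], we separate the large eigenvalues of the Gram matrix $(\operatorname{tr}A_iA_j)_{i,j}$. Let $\Pi$ be its spectral projection for $[0,\sqrt b]$. Put $A'(x)=A(\Pi x)$ and $A''=A-A'$. For $Z\succeq0$,
$$\sum_iA_iZA_i=\sum_iA_i'ZA_i'+\sum_iA_i''ZA_i''.$$
So $\sigma(A')\le1$ and $\Lambda(A_0,A')\le\Lambda(A_0,A)$. Moreover,
$$v(A')\le b^{1/4},\qquad|(I-\Pi)e_i|\le b^{1/4},\qquad\|A_i''\|_F\le\sqrt b .$$
By Lemma 5, the seminorm $N(x)=\max(\|A''(x)\|,\|D(x)\|)$ has $\mu(N)\le\delta$.

Apply Proposition 11 to $A'$ and $N$, and then Lemma 7. The resulting signing has $\lambda_{\max}(A_0+A(s))\le\Lambda(A_0,A)+C\sqrt\eta$ and $\|D(s)\|\le C\eta$. Both errors are at most $\varepsilon$.

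*Counting.* We simplify the replica argument of [AS1]. Discard the indices with $w_i=0$. Let $m_i=\lfloor b/w_i\rfloor\ge b/(2w_i)$, and let $M$ be a common multiple of the $m_i$. For each $i$, partition $\{1,\dots,M\}$ into sets $T$ of size $m_i$.

Take independent uniform $\xi^1,\dots,\xi^M\in\{\pm1\}^n$. To each pair $(i,T)$ attach the matrices
$$\bigoplus_{j=1}^M\mathbf 1_{j\in T}\,\xi_i^jA_i\qquad\text{and}\qquad\bigoplus_{j=1}^M\mathbf 1_{j\in T}\,\xi_i^jD_i,$$
and replace $A_0$ by $A_0^{\oplus M}$. The new instance has $\sigma\le1$ and weights $m_iw_i\le b$. Its $\Lambda$ is no larger than before, as one sees by testing with $Y^{\oplus M}$.

So for every $\xi$, some signing of the pairs makes all $M$ induced signings of the original instance good. For a fixed signing of the pairs, the $M$ induced signings are independent and uniform. If $p$ is the probability that $s$ is good, the union bound gives $1\le2^{\sum_iM/m_i}p^M$. Hence $p\ge4^{-\sum_iw_i/b}$. ∎

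### Proof of Theorem 1

Scale so that $r=2$. Suppose first that $\tau\le2$. For symmetric $H$,
$$\det(I-H^2)^\beta\mathbf 1_{\{\|H\|<1\}}\ge(1-\operatorname{tr}H^2)_+^{\max(1,\beta)}.$$
Jensen's inequality gives $Z_\beta(r)\ge\exp(-2\max(1,\beta)\tau/r^2)$, which suffices.

Now let $\tau>2$. In a suitable basis write $A_i=R_i+D_i$, where $D_i$ is diagonal, $\sigma(R)^2=\nu_*\le1-\varepsilon$, and $\|R_i\|_F^2+\|D_i\|_F^2=\|A_i\|_F^2$. (If $\nu_*=\sigma^2$, take $D_i=0$.) As in [AS1], we encode the Frobenius norm by an extra block. Let $F_i$ be the symmetric dilation of the column $\operatorname{vec}(A_i)/\sqrt{2\tau}$. Then $\sigma(F)^2\le1/2$.

Apply Theorem 2 with accuracy $\varepsilon/4$ and $A_0=0$ to the families $R_i\oplus(-R_i)\oplus F_i$ and $D_i$. Here $w_i\le3\operatorname{tr}A_i^2$ and $\Lambda\le2\sqrt{1-\varepsilon}\le2-\varepsilon$. With probability at least $\exp(-\varepsilon^{-C}\tau)$,
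$$\|A(s)\|\le2-\varepsilon/2\qquad\text{and}\qquad\|A(s)\|_F^2\le8\tau .$$
On this event,
$$-\log\det\big(I-A(s)^2/4\big)\le\frac{\|A(s)\|_F^2/4}{1-\|A(s)\|^2/4}\le\frac{8\tau}\varepsilon=\frac{32\tau}{\varepsilon r^2}.$$
This proves the inequality.

For the converse, take the complete rooted $(\Delta-1)$-ary tree of depth $\ell$, with $A_{uv}=e_ue_v^T+e_ve_u^T$ for each edge $uv$. Then $q=2$ and $\nu\le\Delta$. All signings of a tree are conjugate by diagonal sign matrices, so all have norm $2\sqrt{\Delta-1}\cos\frac\pi{\ell+2}$. Put $r^2=\Delta/\nu_0$. If $\nu_0>1/4$ and $\Delta,\ell$ are large, this norm exceeds $r$, while $q\le q_1r^2$. ∎

### Proof of Corollary 3

We may assume $q>0$. Let $C$ be the constant of Theorem 1. If $q\le2^{-C}\nu_*$, apply that theorem with $\varepsilon=(q/\nu_*)^{1/C}$ and $r^2=4\nu_*/(1-\varepsilon)$. Otherwise apply it with $\varepsilon=1/2$ and $r$ a large constant multiple of $\sqrt q$. This proves the general bound.

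In the three examples, the pair $(\sigma^2,q)$ is bounded by $(\Delta,2)$, $(\delta,\delta^2)$ and $(n,\delta n)$, respectively. Writing complex Hermitian matrices as real symmetric matrices of twice the size preserves operator norms and $\sigma$, and doubles $q$. ∎
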